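\documentclass[11pt]{amsart}
\usepackage{amsthm,amsmath,amssymb,hyperref}

\renewcommand{\H}{\mathbb{H}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\F}{\mathcal{F}}
\newcommand{\A}{\mathcal{A}}
\newcommand{\X}{\mathcal{X}}
\newcommand{\R}{\mathcal{R}}
\newcommand{\W}{\mathcal{W}}
\newcommand{\SSt}{\mathcal{SS}}
\newcommand{\gen}[1]{\langle #1\rangle}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\out}{Out}
\DeclareMathOperator{\aut}{Aut}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\sys}{sys}
\DeclareMathOperator{\Sh}{Sh}
\def\pslc{\mathrm{PSL}(2,\C)}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{dfn}[thm]{Definition}
\numberwithin{equation}{section}

\begin{document}
\title[The largest domain of discontinuity]{The largest domain of discontinuity for a compression body}
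\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $M$ be a compression body without toroidal boundary components whose fundamental group has $n\geq 3$ freely indecomposable factors. We show that the action of $\out(\pi_1(M))$ on the $\pslc$-character variety has a largest domain of discontinuity, and that a point of this domain is separable-stable exactly when its separable elements have translation lengths bounded away from zero. For $n=3$ we show that the last condition always holds. In particular, the primitive-stable representations of $F_3$ form the largest domain of discontinuity for $\out(F_3)$.
\end{abstract}
\maketitle

\section{Introduction}

Let $M$ be a compact hyperbolizable $3$-manifold without toroidal boundary components. The group $\out(\pi_1(M))$ acts on the $\pslc$-character variety $\X(\pi_1(M))$, and a \emph{domain of discontinuity} is an invariant open set on which this action is properly discontinuous. The convex cocompact representations form such a domain. For a handlebody, Minsky \cite{Min} found a strictly larger one, the set of primitive-stable representations. Lee \cite{Lee2} generalized it to the set $\SSt(M)$ of separable-stable representations of a compression body. Jeon-Kim-Ohshika-Lecuire \cite{JKO} and Kim-Lee \cite{KL} then determined the discrete and faithful points of these sets in terms of end invariants.

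A basic question, which goes back to \cite{Min}, is whether these sets account for all of the properly discontinuous behavior. This is one half of the dynamical decomposition of the character variety asked for in Canary's survey \cite{Can}. To our knowledge, it has been answered only for the free group of rank two. There Tan-Wong-Zhang \cite{TWZ} showed that Bowditch's conditions \cite{Bow} define the largest domain of discontinuity in each irreducible level set of the commutator trace, and Lee-Xu \cite{LX} and Series \cite{Ser} identified these conditions with primitive stability. That argument rests on the Farey graph and on the invariance of the commutator trace, and neither is available in higher rank. For a closed orientable surface it is known that no domain of discontinuity meets the boundary of quasi-Fuchsian space (Souto-Storm \cite{SS}, Lee \cite{Lee1}).

From now on $M$ is a compression body without toroidal boundary components. Its fundamental group is a free product of $n$ groups, each infinite cyclic or a closed surface group, and we say that $M$ has $n$ \emph{factors}. We always assume $n\geq 3$. A nontrivial element is \emph{separable} if it lies in a proper free factor. A representation is \emph{separable-stable} if it takes the axes of separable elements to uniform quasi-geodesics in $\H^3$.

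Our main theorem answers the question for three factors.

\begin{thm}\label{thm:three}
If $M$ has three factors, then every domain of discontinuity for $\out(\pi_1(M))$ is contained in $\SSt(M)$. In particular, the set of primitive-stable representations is the largest domain of discontinuity for the action of $\out(F_3)$ on $\X(F_3)$.
\end{thm}

For any number of factors we prove the following. Let $\W(M)$ be the set of characters having a neighborhood $U$ such that $\phi U\cap U\neq\emptyset$ for only finitely many $\phi\in\out(\pi_1(M))$. It contains every domain of discontinuity. Let $\sys(\rho)$ be the infimum of the translation lengths of $\rho(\gamma)$ over separable $\gamma$.

\begin{thm}\label{thm:general}
Let $M$ have $n\geq 3$ factors. Then $\W(M)$ is a domain of discontinuity, hence the largest one, and
$$\SSt(M)=\{\rho\in\W(M) : \sys(\rho)>0\}.$$
Moreover, $\SSt(M)$ is a union of components of $\W(M)$. So no domain of discontinuity meets the boundary of $\SSt(M)$.
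\end{thm}

\begin{cor}\label{cor:discrete}
Let $M$ have $n\geq 3$ factors, and let $\rho$ be a representation, faithful or not, with discrete torsion-free image. Then $\rho$ lies in some domain of discontinuity if and only if it is separable-stable.
\end{cor}

By \cite[Theorem 1.1]{KL}, a discrete and faithful representation therefore lies in a domain of discontinuity if and only if all of its parabolic curves and ending laminations are disc-busting. For $n\geq4$ we do not know whether $\W(M)$ can have a component on which $\sys$ vanishes. We also do not prove ergodicity on the complement of $\W(M)$; see Gelander-Minsky \cite{GM} for what is known in that direction.

The idea is to combine three facts. The action preserves a volume. Lengths of separable elements satisfy Harnack's inequality on $\W(M)$. And a point of $\W(M)$ that is not separable-stable has infinitely many free splittings of bounded size (Section \ref{sec:graphs}). When $\sys>0$, splittings of bounded size occupy only a finite volume, which proves Theorem \ref{thm:general} (Section \ref{sec:sufficient}). Without this hypothesis, a splitting can have long edges hidden inside Margulis tubes. We show that splittings of bounded size form a connected graph (Section \ref{sec:connect}). For three factors we then examine the place in this graph where a deep tube first appears, and contradict either the invariance of the volume form or proper discontinuity (Section \ref{sec:three}).

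Section \ref{sec:graphs} uses Stallings folds \cite{Sta}, the carrier graphs of White \cite{Whi}, and the thick convex hulls and chains of subgraphs of Souto \cite{Sou}; see also Biringer \cite{Bir} and Kapovich-Weidmann \cite{KW}. What we add there is control of a given separable geodesic, for a representation that need not be discrete. Section \ref{sec:connect} is an analogue of Bowditch's theorem that the primitive elements of $F_2$ with small trace form a connected set.

\section{Preliminaries}

We write $\Gamma=\pi_1(M)$ and $G=\pslc$, and fix $o\in\H^3$. The letter $c$ denotes positive constants that depend only on $n$ and may change from line to line. When the representation is understood we omit it from the notation. We write $\ell(\gamma)$ for translation length and $\lambda(\gamma)$ for complex length. Convex cocompact representations are understood to be faithful.

\subsection{Free splittings}
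A free factor $H$ of $\Gamma$ is again a free product of surface groups and infinite cyclic groups, and the finite subgroups of $\out(H)$ have bounded order (Guirardel-Levitt \cite{GL}). An element is \emph{primitive} if it generates an infinite cyclic free factor.

A \emph{splitting} of $\Gamma$ is a minimal action on a simplicial tree $S$ with trivial edge stabilizers. A vertex is \emph{marked} if its stabilizer is nontrivial, and we require unmarked vertices to have valence at least three. Then $S/\Gamma$ has at most $3n$ edges, and there are finitely many splittings up to $\aut(\Gamma)$. A one-edge splitting has the form $H'*H''$, or $H'*\gen t$, in which case we put $H''=tH't^{-1}$. We call $H'$ and $H''$ its \emph{ends}. The stabilizers of two distinct marked vertices are self-normalizing and intersect trivially. Hence:
\begin{equation}\label{eq:inject}
\text{the automorphisms preserving both of them inject into }\out(\Gamma).
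\end{equation}

The \emph{system} of a splitting is the set $\F$ of conjugacy classes of stabilizers of marked vertices, and we call the splitting an \emph{$\F$-tree}. Systems are ordered by inclusion of their members, and chains have at most $2n$ terms. The smallest system $\F_0$ consists of the surface factors, and is empty for a handlebody. A system other than $\{\Gamma\}$ is \emph{proper}. Any two $\F$-trees are related by collapses and expansions of edges through $\F$-trees (Forester \cite{For}, \cite{GL}). All of this applies equally to non-cyclic free factors of $\Gamma$.

\subsection{Separable-stable representations}
Fix a Cayley graph of $\Gamma$. The orbit map of $\rho$ sends the vertex $\gamma$ to $\rho(\gamma)o$ and edges to geodesic segments.

\begin{dfn}
A representation is \emph{separable-stable} if its orbit map sends the geodesics joining the two fixed points at infinity of a separable element to quasi-geodesics, with constants independent of the element.
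\end{dfn}

The set $\SSt(M)$ is a domain of discontinuity containing the convex cocompact representations \cite{Lee2}, and clearly $\sys>0$ on it. For a free group, primitive stability is the same condition for primitive elements only. The two conditions agree: if $\gamma$ lies in a proper free factor and $t$ is primitive in a complement, then $\gamma^jt\gamma^j$ is primitive and its axis converges to that of $\gamma$.

We use Sullivan's stability theorem in two cases.

\begin{thm}[Sullivan \cite{Sul}]\label{sullivan}
\begin{enumerate}
\item For a non-cyclic free factor $H$, an interior point of the set of discrete and faithful representations of $H$ is convex cocompact.
\item Suppose that every pair of parabolics near a given pair of parabolics freely generates a discrete group. Then the given pair generates a geometrically finite group, whose parabolics are all conjugate to powers of the generators.
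\end{enumerate}
\end{thm}

\subsection{Convex hulls}
Let $H$ be a nontrivial torsion-free convex cocompact group, with limit set $\Lambda(H)$ and convex hull $C(H)$. Every point of $C(H)$ is within $c$ of a geodesic with endpoints in $\Lambda(H)$. Fix $\epsilon_0<1$ smaller than the Margulis constant. The \emph{thick hull} $T(H)$ is the closed convex hull of the union of $C(H)$ and the tubes $\{x: d(x,hx)\leq\epsilon_0\}$, $h\in H\setminus\{1\}$. It lies within $c$ of this union, it increases with $H$, and $T(H)/H$ is compact.

If $x,y$ have projections $p,p'$ to a closed convex set and $d(p,p')\geq\epsilon_0$, then
\begin{equation}\label{eq:proj}
d(x,y)\geq d(x,p)+d(p,p')+d(p',y)-c.
\end{equation}
Nontrivial elements move each boundary point of $T(H)$ by at least $\epsilon_0$, so
\begin{equation}\label{eq:diverge}
d(x,hx)\geq 2d(x,T(H))-c\qquad\text{for } h\in H\setminus\{1\}.
\end{equation}

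\subsection{The volume form}
For a free factor $H$, let $\R(H)\subset\Hom(H,G)$ consist of the representations that are quasi-Fuchsian on the surface factors. If $H$ is cyclic, then $\R(H)=G$ carries the holomorphic Haar form. If $H$ is a surface group, then $\R(H)$ is a principal $G$-bundle over quasi-Fuchsian space, and carries the product of the Haar form and Goldman's symplectic volume form \cite{Gol}. In general we take the product over the factors. The resulting form is invariant under conjugation. It is also invariant up to sign under $\aut(H)$, which is generated by automorphisms and permutations of factors, partial conjugations and transvections \cite{FR}.

Let $\X^*(H)$ be the manifold of conjugacy classes of non-elementary elements of $\R(H)$. Dividing by the Haar form gives a nowhere vanishing holomorphic volume form $\omega_H$ on $\X^*(H)$. For $H=\gen{a,b}$ free, it is a constant multiple of $d\tr a\wedge d\tr b\wedge d\tr ab$. Let $m$ and $\mu$ be the associated measures on $\R(H)$ and $\X^*(H)$. We normalize Haar measure so that $g\mapsto g^{-1}o$ pushes it to hyperbolic volume, and let $v$ be the volume of a unit ball.

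For a Borel function $f\geq0$ on $\R(H)$, put
$$N_f(\sigma)=\sum_{[\phi]\in\out(H)}\int_G f\big(g(\sigma\circ\phi)g^{-1}\big)\,dg .$$
Suppose that $U\subset\X^*(H)$ is Borel and that no point lies in $\phi U$ for more than $\nu$ elements $\phi\in\out(H)$. Then the invariance of $\mu$ gives
\begin{equation}\label{eq:count}
\int_U N_f\,d\mu\leq\nu\int_{\R(H)} f\,dm .
\end{equation}

Finally, a subset of $\X(H)$ is bounded if and only if the translation lengths of a finite set of generators, and of their pairwise products, are bounded on it. It is then contained in the image of a compact subset of $\Hom(H,G)$ (see Morgan-Shalen \cite{MS}).

\section{The wandering set}

The first lemma follows an argument of Minsky \cite[Lemma 3.2]{Min}.

\begin{lem}\label{lem:cc}
Every $\rho\in\W(M)$ is convex cocompact on each proper free factor.
\end{lem}
\begin{proof}
It suffices to treat $\Gamma=H*H'$ where $H$ has $n-1\geq2$ factors. If $\rho|_H$ is not discrete and faithful, there are distinct $h_j\in H$ with $\rho(h_j)\to1$. Let $\phi_j$ be conjugation by $h_j$ on $H$ and the identity on $H'$. The $\phi_j$ are distinct in $\out(\Gamma)$ by \eqref{eq:inject}, and $\rho\circ\phi_j\to\rho$, a contradiction. Since $\W(M)$ is open and restriction to $H$ is an open map, Theorem \ref{sullivan} applies.
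\end{proof}

So $\W(M)\subset\X^*(\Gamma)$, and the length of a separable element is a positive pluriharmonic function on $\W(M)$. Let $U$ be connected and relatively compact in $\W(M)$. By Harnack's inequality there is $C_U$ such that
\begin{equation}\label{eq:harnack}
\sup_U\ell(\gamma)\leq C_U\inf_U\ell(\gamma)\qquad\text{and}\qquad |d\lambda(\gamma)|\leq C_U\,\ell(\gamma)\ \text{ on }U
\end{equation}
for all separable $\gamma$. Norms refer to a fixed Hermitian metric on $\W(M)$.

\begin{prop}\label{prop:proper}
If $K\subset\W(M)$ and $K'\subset\X(\Gamma)$ are compact, then $\phi K$ meets $K'$ for only finitely many $\phi\in\out(\Gamma)$. In particular, $\W(M)$ is a domain of discontinuity.
\end{prop}
\begin{proof}
We may replace $K$ by a small ball $U$ whose translates overlap with bounded multiplicity. Choose generators lying in the factors of $\Gamma$. As $n\geq3$, their nontrivial pairwise products are separable. By \eqref{eq:harnack}, the sets $\phi U$ that meet $K'$ lie in a fixed bounded set. Their restrictions to a surface factor lie in the mapping class group orbit of a compact subset of quasi-Fuchsian space, and only finitely many translates of that subset meet a bounded set. So these sets $\phi U$ lie in the image of a compact subset of $\R(\Gamma)$, which has finite measure. Each has measure $\mu(U)>0$, so there are finitely many.
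\end{proof}

\begin{lem}\label{lem:disjoint}
If $\rho\in\W(M)$, the two ends of any one-edge splitting of $\Gamma$ have disjoint limit sets.
\end{lem}
\begin{proof}
Follow a ray towards a common limit point. For $\Gamma=H'*H''$ we obtain sequences of distinct elements $a_j\in H'$ and $b_j\in H''$ with $d(a_jo,b_jo)$ bounded. Let $\phi_j$ be conjugation by $a_j$ on $H'$ and by $b_j$ on $H''$. For $\Gamma=H'*\gen t$ we obtain such sequences in $H'$ with $d(a_jo,tb_jo)$ bounded. Let $\phi_j$ fix $H'$ and send $t$ to $a_j^{-1}tb_j$. One of the ends is non-cyclic, so the $\phi_j$ are distinct in $\out(\Gamma)$. But the characters $\rho\circ\phi_j$ are bounded, contradicting Proposition \ref{prop:proper}.
\end{proof}

\section{Carrier graphs}\label{sec:graphs}

In this section we fix $\rho\in\W(M)$ and reduce separable-stability to a finiteness statement.

\subsection{Graphs and steps}
Let $\F$ be a proper system. An \emph{$\F$-graph} $Y$ is an $\F$-tree $S$ with an equivariant choice of a point of $\H^3$ for each unmarked vertex, and of a point of $T(H)$ for each half-edge at a marked vertex with stabilizer $H$. Each edge becomes a geodesic segment, possibly of length zero. Replacing the marked vertices by copies of their thick hulls gives a geodesic space $\widetilde Y$, with a proper cocompact action of $\Gamma$ and an equivariant $1$-Lipschitz map to $\H^3$. The \emph{length} of $Y$ is the total length of the edges of $S/\Gamma$.

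A \emph{cycle} in $S/\Gamma$ is an embedded circle with at most one marked vertex, or an embedded arc that joins two marked vertices and contains no other. The \emph{girth} of $Y$ is the least length of a cycle. A \emph{deformation} consists of finitely many continuous motions of the chosen points, and of collapses or expansions of edges of length zero, through $\F$-graphs. Any two $\F$-graphs are joined by a deformation, along which length and girth vary continuously.

Collapsing a cycle of length at most $L$ produces a larger system $\F'$, and we call the passage from $\F$ to $\F'$ an \emph{$L$-step}. The new vertex group is either cyclic, with a generator of length at most $L$, or has a one-edge splitting whose ends belong to $\F$ and have thick hulls at distance at most $L$. The cycle lies within $L+c$ of the new thick hull, by \eqref{eq:diverge} in the cyclic case. So if $\F'$ is proper, we obtain an $\F'$-graph by moving endpoints of edges at most $L+c$. A system is \emph{$L$-assembled} if it is reached from $\F_0$ by $L$-steps.

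\begin{lem}\label{lem:locfin}
For fixed $\F$ and $L$, only finitely many $\F$-trees carry an $\F$-graph of length at most $L$.
\end{lem}
\begin{proof}
The members of $\F$ act cocompactly on their thick hulls. So a spanning tree of $S/\Gamma$, with the remaining edges attached, lifts to a subset of $\widetilde Y$ of bounded diameter. This gives a free decomposition of $\Gamma$ whose stable letters, together with conjugates of fixed generators of the members of $\F$, move some point a bounded distance. If $\phi$ carries a standard decomposition to this one, then $\rho\circ\phi$ is bounded. By Proposition \ref{prop:proper} there are finitely many classes $[\phi]$, and each determines the tree up to finitely many choices.
\end{proof}

The goal of this section is the following.

\begin{prop}\label{prop:reduce}
There is $L_0$, depending only on $n$, with the following property. Suppose that $\rho\in\W(M)$ is not convex cocompact. Then $\{\Gamma\}$ is reached from every proper system by $L_0$-steps. If only finitely many $L_0$-assembled systems have a one-edge graph of length at most $L_0$, then $\rho$ is separable-stable.
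\end{prop}

\subsection{Shortening a graph}
Suppose that $Y$ has girth greater than $6nr$. From each edge delete the points at distance greater than $r$ from both of its endpoints. The remaining components of $S/\Gamma$ are the \emph{$r$-pieces}, and the newly created leaves are the \emph{terminals}. No piece contains a cycle.

A piece without a marked vertex lifts to a finite tree with geodesic edges, whose leaves are terminals $x_i\in\H^3$. In this case put $H=1$. A piece with a marked vertex of stabilizer $H$ lifts to a finite forest. Each component has one extra leaf, its \emph{root}, in $T=T(H)$, and can be translated by $H$ independently of the others. We call any such tree or forest, with the same terminals up to $H$, a \emph{net}. A net is \emph{$\eta$-minimal} if its length is within $\eta$ of the infimum. A \emph{root path} joins a terminal to its root. A \emph{passage} is the geodesic between two distinct terminals in the space obtained by attaching all $H$-translates of the net to $T$, or in the net itself if $H=1$.

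Replacing pieces by other nets, and then straightening edges at vertices of valence two, gives a new $\F$-graph. Deformations of nets are defined as for graphs, and induce deformations of graphs.

\begin{lem}\label{lem:nets}
\begin{enumerate}
\item In an $\eta$-minimal net, the length of a passage exceeds the distance between its endpoints by at most $c(\eta+1)$. The root path of $x$ has length at most $d(x,T)+c(\eta+1)$.
\item Two nets of length at most $K$ with the same terminals are joined by a deformation through nets of length at most $K+c$.
\end{enumerate}
\end{lem}
\begin{proof}
First we fix the translates $x_i$, and let $N,N'$ be nets on these points. Let $p_i$ be the projection of $x_i$ to $T$. By tree approximation (see \cite[Chapter 6]{Bow2}), there is a finite metric tree $\Sigma$ with a $1$-Lipschitz map to $\H^3$ which contains the $p_i$ and the vertices of $N$ and $N'$, and increases distances between them by at most $c$. The subtree $\Sigma_0$ spanned by the roots and the $p_i$ maps within $c$ of $T$; it is empty if $H=1$. Choose a continuous map $\pi:\Sigma\to\H^3$, within $c$ of the given one, with $\pi(\Sigma_0)\subset T$.

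Glue $N$ to $\Sigma_0$ along the roots. Map the resulting tree $\tau$ to $\Sigma$, sending edges to arcs, and give it the induced edge lengths. Fold $\tau$ continuously until this map is injective. The length outside $\Sigma_0$ never increases. At each time we obtain a net by discarding $\Sigma_0$ and the branches without terminals, placing roots and branch points by $\pi$, and making edges geodesic. Its length exceeds the length outside $\Sigma_0$ by at most $c$. The final net is determined by $\Sigma$ and $\Sigma_0$, so it is the same for $N'$. This proves (2) for fixed translates.

An arc of $\tau$ of length $l$ whose endpoints are at distance $l'$ in $\Sigma$ has image of length at most $(l+l')/2$. So the folding saves at least $(l-l')/2$. If $N$ is $\eta$-minimal among nets on the points $x_i$, then $l-l'\leq2\eta+c$. This proves (1) for passages between the $x_i$. Applied to the arc from $x_i$ to $p_i$, it gives
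\begin{equation}\label{eq:root}
(\text{length of the root path of }x_i)+d(\text{root},p_i)\leq d(x_i,T)+2\eta+c .
\end{equation}
The case $H=1$ is now complete.

For $H\neq1$, put $\gen{x,y}=\frac12\max\{0,\,d(x,T)+d(y,T)-d(x,y)\}$. If this is large, then by \eqref{eq:proj} the projections of $x$ and $y$ are close, and $\gen{x,y}$ is within $c$ of the Gromov product based at either of them. Together with \eqref{eq:diverge}, this gives
\begin{equation}\label{eq:gromov}
\gen{x,z}\geq\min\{\gen{x,y},\gen{y,z}\}-c,\qquad \gen{x,hx}\leq c\quad(h\neq1).
\end{equation}
By \eqref{eq:root}, the root paths of two terminals $x,y$ in one component share a segment of length at most $\gen{x,y}+2\eta+c$.

Since components can be translated, it remains in (1) to treat the passage from $x$ to $hy$, where $x,y$ lie in one component and $h\neq1$. By \eqref{eq:root} and \eqref{eq:proj}, its length is at most $d(x,hy)+2\gen{x,hy}+4\eta+c$. If $\gen{x,hy}$ is large, then $\gen{x,y}\leq c$ by \eqref{eq:gromov}. Shrink the shared segment to the root, at a cost of $c(\eta+1)$. Now $x$ and $y$ lie in different components, and the passage from $x$ to $hy$ has length at least $d(x,hy)+2\gen{x,hy}$. The case already proved gives $\gen{x,hy}\leq c(\eta+1)$, and (1) follows.

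For (2), fix a large constant $c_1$ and link two terminals if $\gen{x_i,hx_j}>c_1$ for some $h$. Choose the translates $x_i$ so that $h=1$ along a spanning forest of this relation. By \eqref{eq:gromov}, we then have $\gen{x_i,hx_j}\leq c_1$ for all $i,j$ and all $h\neq1$. Given any net, deform it to one that is $1$-minimal for its own translates. Then, at bounded cost, shrink the segment shared by any two terminals with $\gen{x,y}\leq c_1$. The terminals of each component are now images of the chosen $x_i$ under a single element of $H$. After translating the components, the case of fixed translates applies.
\end{proof}

Let $Y^*$ be obtained from $Y$ by replacing each $r$-piece with a $1$-minimal net that is no longer than the piece.

Suppose that $\gamma$ acts hyperbolically on $S$. The endpoints of the edges along its axis form a sequence in $\H^3$. We say that $\gamma$ is \emph{$D$-straight} in $Y$ if the broken geodesic through this sequence, traversed at unit speed with a pause of unit time at each term, is a $(D,D)$-quasi-geodesic. Elements fixing a vertex are straight by convention. By stability of quasi-geodesics, deleting terms of the sequence, or moving them a bounded distance, changes $D$ by a controlled amount. So straightness survives an $L$-step, with a constant depending only on $D$ and $L$.

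The second part of the next lemma says that errors do not accumulate under repeated shortening.

\begin{lem}\label{lem:shorten}
There is $D_0$ with the following property. Given $\eta$ and $D$, let $r$ be sufficiently large and let $Y$ have girth greater than $6nr$.
\begin{enumerate}
\item If every $r$-piece is $\eta$-minimal, then $\rho$ is convex cocompact, and every element is straight in $Y$ with a constant depending only on $\eta$, $r$ and $n$.
\item An element that is $D$-straight in $Y$ is $D_0$-straight in $Y^*$.
\end{enumerate}
\end{lem}
\begin{proof}
A geodesic of $\widetilde Y$ between terminals consists of passages and deleted segments. Any subpath of length at most $r$ lies in one passage or in one edge. Under the hypothesis of (1), it maps to a $(1,c(\eta+1))$-quasi-geodesic by Lemma \ref{lem:nets}. For large $r$, the local-to-global principle shows that the whole geodesic maps to a uniform quasi-geodesic. Hence the orbit map is a quasi-isometric embedding. Each passage has length at least $2r$ and boundedly many edges, so straightness follows.

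In (2), the broken geodesic of $\gamma$ stays within a distance depending on $D$ of the axis of $\rho(\gamma)$. A terminal on it is at distance at least $r$ from both ends of a geodesic edge. So for large $r$ the terminals lie within $1$ of the axis and project to it in the correct order, and the two terminals of a passage are at least $10$ apart. In $Y^*$, before straightening, $\gamma$ runs through the same terminals, and its passages are $(1,c)$-quasi-geodesics with boundedly many edges. This gives a constant independent of $D$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:reduce}]
Suppose that $\gamma$ is $D$-straight in an $\F$-graph $Y$. Choose $r$ for $\eta=2$ and $\max\{D,D_0\}$. As long as the girth exceeds $6nr$, Lemma \ref{lem:shorten} shows that $Y^*$ is shorter than $Y$ by at least $1$, and that $\gamma$ is $D_0$-straight in it. So we eventually find a cycle of length at most $6nr$. Collapse it and repeat. After at most $2n$ steps we reach $\{\Gamma\}$, and by minimality the last graph consists of its cycle, which is a single edge. All constants depend only on $D$ and $n$. Taking $\gamma=1$ proves the first assertion.

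Now let $\gamma$ be separable, and let $H$ be a free factor with $n-1$ factors containing it. Run the same procedure for $H$, starting from its surface factors and tracking no element. Either it reaches $\{H\}$, or it stops at a graph to which Lemma \ref{lem:shorten}(1) applies. Attaching one edge for the remaining factor turns graphs and steps for $H$ into graphs and steps for $\Gamma$. In both cases $\gamma$ is uniformly straight in a graph whose system is uniformly assembled. By the previous paragraph, there are $L_0$ and $D$, depending only on $n$, such that $\gamma$ is $D$-straight in a one-edge graph of length at most $L_0$ with $L_0$-assembled system.

By hypothesis and Lemma \ref{lem:locfin}, finitely many trees occur. For each of them the edge ranges over a bounded set, by Lemma \ref{lem:disjoint}. After increasing $D$ we may therefore use finitely many graphs $Y$. Each $\widetilde Y$ is equivariantly quasi-isometric to the Cayley graph, and the axis of $\gamma$ in $\widetilde Y$ maps to a uniform quasi-geodesic. Stability of quasi-geodesics shows that $\rho$ is separable-stable.
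\end{proof}

\section{Sufficient condition}\label{sec:sufficient}

In this section we prove Theorem \ref{thm:general}. The main point is the following.

\begin{prop}\label{prop:sufficient}
If $\rho\in\W(M)$ and $\sys(\rho)>0$, then $\rho$ is separable-stable.
\end{prop}

The vertex groups of an assembled system can have arbitrarily large convex cores. We avoid this difficulty by gluing near the boundaries of the cores.

Fix $L$, and a compact subset of the quasi-Fuchsian space of each surface factor. We make two definitions by induction on the number of factors of a free factor $H$. A one-edge splitting of $H$ is \emph{bounded} for $\sigma\in\R(H)$ if $\sigma$ is built on its two ends, their limit sets are disjoint, and their convex hulls are at distance at most $L$. The representation $\sigma$ is \emph{built} if it is convex cocompact and one of the following holds:
\begin{itemize}
\item $H$ is cyclic, with a generator of length at most $L$;
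\item $H$ is a surface group, and $\sigma$ lies in the $\out(H)$-orbit of the fixed compact set;
\item $H$ has a splitting that is bounded for $\sigma$.
\end{itemize}
The \emph{shell} of $\sigma$ is $\Sh(\sigma)=\{x: 1\leq d(x,C(\sigma(H)))\leq L+3\}$. Let $\Sh_0(\sigma)$ be its intersection with the Dirichlet domain centered at $o$. The next lemma is related to the bending estimates of Bridgeman-Canary \cite{BC}.

\begin{lem}\label{lem:shell}
There is $V$, depending only on $L$ and $n$, such that $\vol\Sh_0(\sigma)\leq V$ for every built representation of a non-cyclic $H$.
\end{lem}
\begin{proof}
Say that $P<H$ \emph{branches} if every point of a geodesic with endpoints in $\Lambda(P)$ lies at bounded distance from the projection to that geodesic of a point of $\Lambda(H)$. We claim that $H$ branches, with a bound depending only on $L$ and $n$. For a surface group this holds because the limit set is connected. Otherwise take a bounded splitting. Its non-cyclic vertex groups branch by induction. Its cyclic ones branch because their generators have length at most $L$ and $\Lambda(H)$ has a third point.

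Normalize the geodesic to be $(0,\infty)$ and the point to have height one. Suppose that $\Lambda(H)$ misses the annulus $e^{-K}\leq|z|\leq e^K$. The hulls of the vertex groups, with the shortest segments between adjacent ones, form a connected set accumulating at $0$ and $\infty$. So some such hull $C(P)$ comes within $L$ of the unit hemisphere. If $K>L$, then $\Lambda(P)$ has points on both sides of the annulus. Since $P$ branches, $K$ is bounded. This proves the claim.

Consequently every $x\in\Sh(\sigma)$ sees three limit points at visual distances bounded below. Let $p$ be the projection of $x$ to $C(H)$. Let $\Delta_x$ be the disc at infinity cut off, on the side away from $p$, by the plane through $x$ orthogonal to $[p,x]$. It misses $\Lambda(H)$. By the Schwarz lemma, its area in the Poincar\'e metric of $\partial\H^3\setminus\Lambda(H)$ is at least a constant $a>0$.

If $\zeta\in\Delta_x$, the angle between $[p,\zeta)$ and $[p,x]$ is at most a constant $\theta<\pi/2$. If also $\zeta\in\Delta_{x'}$, the triangle $pp'\zeta$ has angles at least $\pi/2-\theta$ at $p$ and $p'$, so $d(p,p')$ is bounded. Hence $\{x\in\Sh(\sigma):\zeta\in\Delta_x\}$ has volume at most a constant $b$. The conformal boundary has area $4\pi|\chi(H)|$, and Fubini's theorem gives $a\vol\Sh_0(\sigma)\leq4\pi b|\chi(H)|$. This bounds the volume in terms of $L$ and $\Gamma$, and we allow $V$ this dependence on the genera of the fixed group $\Gamma$.
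\end{proof}

\begin{lem}\label{lem:finitevol}
For every free factor $H$ with at least two factors, including $\Gamma$, there is an integrable function $f\geq0$ on $\R(H)$ such that $N_f(\sigma)$ is at least the number of splittings that are bounded for $\sigma$.
\end{lem}
\begin{proof}
We prove this by induction, together with the following statement for proper free factors $H$. There is a Borel set $B(H)\subset\R(H)$ of finite measure that meets the $\aut(H)$-orbit of every built $\sigma$ with $o\in\Sh(\sigma)$. For cyclic $H$ these $\sigma$ form a relatively compact set.

For a splitting $H=H'*H''$, let $B=B(H')\times B(H'')$. For a splitting $H=H'*\gen t$, let
$$B=\{\sigma:\ \sigma|_{H'}\in B(H'),\ \ \sigma(t)^{-1}o\in\Sh_0(\sigma|_{H'})\}.$$
In both cases $m(B)<\infty$, by Lemma \ref{lem:shell} and the obvious bound for cyclic shells.

Suppose that the splitting is bounded for $\sigma$. Let $K'$ and $K''$ be the closed $(L+2)$-neighborhoods of the hulls of its ends. Their intersection is a compact convex body, so its boundary is connected. This boundary is covered by $\partial K'$ and $\partial K''$, and meets both because $K'$ and $K''$ are unbounded. So there is a point in $\partial K'\cap\partial K''$. The unit ball about this point lies in the shells of both ends. Whenever $g^{-1}o$ lies in this ball, there is an automorphism $\psi$ preserving both ends with $g(\sigma\circ\psi)g^{-1}\in B$. By \eqref{eq:inject}, these automorphisms contribute at least $v$ to $N_{1_B}(\sigma)$. Distinct splittings in one $\aut(H)$-orbit contribute through disjoint subsets of $\out(H)$. So we may take $f=v^{-1}\sum1_B$, summed over representatives of the finitely many orbits of one-edge splittings.

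It remains to construct $B(H)$ for non-cyclic $H$. The group $\out(H)$ acts properly on convex cocompact characters, with stabilizers of bounded order. Let $U$ be a Borel set containing one point from each orbit of built characters. We have $\mu(U)<\infty$, by \eqref{eq:count} if $H$ splits and by compactness if $H$ is a surface group. Choose representatives $\sigma$ of the points of $U$ in a Borel way, and put
$$B(H)=\{g\sigma g^{-1}: [\sigma]\in U,\ g^{-1}o\in\Sh_0(\sigma)\}.$$
Its measure is at most $V\mu(U)$. It meets every required orbit, since inner automorphisms move any point of $\Sh(\sigma)$ into $\Sh_0(\sigma)$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:sufficient}]
We may assume that $\rho$ is not convex cocompact. Let $U$ be a small ball about $\rho$. Since $\sys(\rho)>0$, the thick hull of each proper free factor lies at uniformly bounded distance from its convex hull.

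Consider a one-edge graph of length at most $L_0$ with $L_0$-assembled system. For this splitting, and for each splitting arising in the steps that assemble it, the two ends contain elements whose axes are at uniformly bounded distance. The four endpoints of these axes remain distinct on $\W(M)$, by Lemmas \ref{lem:cc} and \ref{lem:disjoint}. Their cross-ratio is thus a holomorphic function omitting $0$, $1$ and $\infty$. The axes are far apart only when it is near a certain one of these values. By Montel's theorem, the axes stay at uniformly bounded distance on $U$.

Using \eqref{eq:harnack} for the cyclic vertex groups, we can therefore choose $L$ and the compact sets so that all of these splittings of $\Gamma$ are bounded at every point of $U$. By Lemma \ref{lem:finitevol} and \eqref{eq:count}, there are finitely many. Now apply Proposition \ref{prop:reduce}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:general}]
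The first two assertions follow from Propositions \ref{prop:proper} and \ref{prop:sufficient}. By \eqref{eq:harnack}, the condition $\sys>0$ is open and closed in $\W(M)$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:discrete}]
Let $\rho\in\W(M)$ have discrete torsion-free image. By the density theorem (Namazi-Souto \cite{NS}, Ohshika \cite{Ohs}), $\rho(\Gamma)$ is an algebraic limit of geometrically finite groups. So $\rho$ is a limit of points of $\W(M)$ with geometrically finite image. In a geometrically finite group the lengths of loxodromic elements are bounded below. By Theorem \ref{thm:general} these points are separable-stable, and hence so is $\rho$. The converse is Lee's theorem.
\end{proof}

\section{Connecting short graphs}\label{sec:connect}

In this section $\rho\in\W(M)$ is not convex cocompact, and $n\geq3$ is still arbitrary. Let $\A_L$ be the set of proper $L$-assembled systems that have a graph of length at most $L$. Join $\F$ and $\F'$ in $\A_L$ by an edge if $\F'$ is obtained by collapsing a cycle in an $\F$-graph of length at most $L$.

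\begin{prop}\label{prop:connected}
For every $L$ there is $L'$ such that $\A_L$ lies in one component of $\A_{L'}$.
\end{prop}

We first deduce this from the following lemma.

\begin{lem}\label{lem:morse}
If $L$ is large enough in terms of $n$, then any two $\F$-graphs of girth at most $L$ are joined by a deformation through graphs of girth at most $2L$.
\end{lem}

\begin{proof}[Proof of Proposition \ref{prop:connected}]
Define $\A_L(\F)$ like $\A_L$, but with the steps starting at $\F$. It is nonempty for $L\geq L_0$ by Proposition \ref{prop:reduce}. We prove the statement for $\A_L(\F)$ by downward induction on $\F$, with $L'$ depending only on $L$ and $n$. We may assume that $L$ is large.

Let $Y$ be an $\F$-graph, and let $Z\subset S/\Gamma$ be a union of edges of length at most $2L$ that contains a cycle. We associate to $Z$ a component of $\A_{L'}(\F)$. If $Z=S/\Gamma$, then $Y$ has bounded length and we take the component of $\F$. Otherwise, collapsing $Z$ gives a proper system $\F_Z>\F$. It is reached from $\F$ by bounded steps, collapsing one cycle at a time. By induction, for any bounded $L_1\geq L$ the set $\A_{L_1}(\F_Z)$ lies in a single component, and we take that one.

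If $Z\subset Z'$, the associated components agree when $L'$ is large enough. Indeed, if $Z'\neq S/\Gamma$, then $\F_{Z'}$ is reached from $\F_Z$ by bounded steps. If $Z\neq Z'=S/\Gamma$, then $\F_Z$ has a graph of bounded length, and is joined to $\F$ by collapsing cycles one at a time.

For $Y$ of girth at most $2L$, let $Z$ be the union of all edges of length at most $2L$. Under a small motion $Z$ can only decrease. So the associated component is constant along deformations of girth at most $2L$. Every member of $\A_L(\F)$ lies in the component associated to some $\F$-graph of girth at most $L$, namely the graph of its first step, or its own graph if it equals $\F$. Lemma \ref{lem:morse} completes the induction.
\end{proof}

\begin{proof}[Proof of Lemma \ref{lem:morse}]
Put $r=L/100n$. By a \emph{track} $w$ we mean a pair of distinct nontrivial vertex stabilizers, or an element fixing no vertex. Let $|w|_Y$ be the distance in $\widetilde Y$ between the two thick hulls, or the translation length in $\widetilde Y$. Let $|w|_\rho\leq|w|_Y$ be the same quantity in $\H^3$. The girth of $Y$ is the minimum of $|w|_Y$. We claim that there is $c_1$, independent of $L$, such that
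\begin{equation}\label{eq:track}
|w|_{Y^*}\leq\max\{|w|_Y,\ |w|_\rho+c_1\}
\end{equation}
whenever $Y$ has girth at least $L$ and $|w|_Y\leq2L$.

The path realizing $|w|_Y$ contains at most $200n$ passages and root paths. By Lemma \ref{lem:nets}, their total excess in $Y^*$ over the corresponding distances in $\H^3$ is at most a constant $c_2$. If their total excess in $Y$ is at least $c_2$, then $|w|_{Y^*}\leq|w|_Y$. Otherwise the path maps to a $(1,c_2)$-quasi-geodesic on each subpath of length $r$, and its root paths are within $c_2$ of being shortest paths to the hulls. Its length is at most $200nr$, so for large $r$ we get $|w|_Y\leq|w|_\rho+c$. Since $|w|_{Y^*}\leq|w|_Y+c_2$, this proves \eqref{eq:track}.

Call $Y$ \emph{thin} if some track has $|w|_\rho\leq L$ and $|w|_Y\leq L+c_1$. Graphs of girth at most $L$ are thin. We prove by induction on the integer $K$ that two thin graphs joined by a deformation through graphs of length at most $K$ are joined by one of girth at most $2L$. This is clear for $K\leq 2L$.

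Only finitely many of the parameter intervals on which the girth exceeds $L$ contain a graph of girth $2L$. We treat them separately, and so assume that the girth is at least $L$ throughout. Let $Y$ be an endpoint. By \eqref{eq:track}, $Y^*$ is thin. Lemma \ref{lem:nets}(2) joins $Y$ to $Y^*$ through graphs in which the nets have total length at most $6nr+c$. Their girth is at most $L+c_1+6nr+c\leq2L$. It is therefore enough to join the two shortened endpoints through graphs of length at most $K-1$.

Fix a large $\eta$, depending only on $n$, and assume that $r$ is large in terms of $\eta$. Choose closely spaced graphs $Y_0,\dots,Y_k$ along the deformation. By Lemma \ref{lem:shorten}(1), the nets of $Y_j^*$ save at least $\eta-1$. Carry these nets along the deformation from $Y_j$ to $Y_{j+1}$, moving only their terminals; the length changes by at most $1$. The resulting graph and $Y^*_{j+1}$ are both obtained from $Y_{j+1}$ by replacing its $(r+1)$-pieces. Join them using Lemma \ref{lem:nets}(2), treating first the pieces whose length decreases. Throughout, the length is at most $K-\eta+2+c\leq K-1$.
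\end{proof}

\section{The case of three factors}\label{sec:three}

We now assume $n=3$. Call a system \emph{simple} if each of its members has one factor. The other proper systems have the form $\{H\}$ or $\{H,P\}$, where $H$ has two factors and $P$ has one.

For a loxodromic $g$, put $s(g)=|\sinh(\lambda(g)/2)|\geq\ell(g)/2$. If $x$ is at distance $R$ from the axis, then
\begin{equation}\label{eq:displace}
\sinh^2\big(d(x,gx)/2\big)=\sinh^2\big(\ell(g)/2\big)+s(g)^2\sinh^2R .
\end{equation}
Let $R(g)$ be the radius of the tube $T(g)=T(\gen g)$, and define the \emph{depth}
$$q(g)=s(g)\sinh R(g).$$
The depth is large when $g$ is short but moves the boundary of its tube far. If $R(g)>0$, some power $p=g^k$ with $k\geq1$ moves $\partial T(g)$ by exactly $\epsilon_0$, and \eqref{eq:displace} gives
\begin{equation}\label{eq:power}
k\,\ell(g)\lesssim s(p)\asymp e^{-R(g)} .
\end{equation}
The symbols $\lesssim$ and $\asymp$ hide uniform multiplicative constants. For a proper system $\F$, let $q(\F)<\infty$ be the supremum of the depths of the primitive elements in its members, or zero if there are none.

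Let $g$ be primitive in a proper free factor $H$. The translates of $T(g)$ by $H\setminus\gen g$ are disjoint from it. So a point moved at most $L$ by an element of $H\setminus\gen g$ is at distance at least $R(g)-L/2$ from the axis of $g$. By \eqref{eq:displace},
\begin{equation}\label{eq:margulis}
\text{if $g$ also moves this point at most $L$, then $q(g)$ is bounded in terms of $L$.}
\end{equation}

Theorem \ref{thm:three} follows from three lemmas. We state them, deduce the theorem, and prove them afterwards.

\begin{lem}\label{lem:nonew}
For $\rho\in\W(M)$ and $L>0$ there is $Q$ with the following property. Let $\F$ be a nonempty simple $L$-assembled system, and let $\F'$ be obtained by collapsing a cycle in an $\F$-graph of length at most $L$. Then $q(\F')\leq\max\{Q,q(\F)\}$.
\end{lem}

\begin{lem}\label{lem:exit}
For $\rho\in\W(M)$ and $L>0$ there is $Q$ with the following property. Suppose that $\Gamma=H*\gen g$, that $\{H\}$ is $L$-assembled, and that $g$ moves a point $x\in T(H)$ at most $L$. Then $q(g)\leq\max\{Q,q(\{H\})\}$.
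\end{lem}

\begin{lem}\label{lem:simple}
For almost every $\rho\in\W(M)$ and all $L$ and $Q$, only finitely many simple systems $\F\in\A_L$ have $q(\F)\leq Q$.
\end{lem}

\begin{proof}[Proof of Theorem \ref{thm:three}]
By Theorem \ref{thm:general}, $\SSt(M)$ is closed in $\W(M)$. So it suffices to treat a point $\rho$ as in Lemma \ref{lem:simple} that is not convex cocompact. By Proposition \ref{prop:connected}, for some $L$ there is a component $\mathcal C$ of $\A_L$ containing $\F_0$ and $\A_{L_0}$. By Proposition \ref{prop:reduce}, it is enough to show that $\mathcal C$ is finite.

Each system has finitely many larger neighbors in $\mathcal C$, by Lemma \ref{lem:locfin}. Consider an edge $\F<\F'$ of $\mathcal C$ with $\F\neq\F_0$. If $\F$ is simple, Lemma \ref{lem:nonew} applies. Otherwise $\F=\{H\}$ and $\F'=\{H,\gen g\}$, where $g$ moves a point of $T(H)$ at most $2L$, and Lemma \ref{lem:exit} applies. So there is $Q\geq q(\F_0)$ such that $q(\F')\leq\max\{Q,q(\F)\}$ along every edge. Since also $q(\F)\leq q(\F')$ and $\mathcal C$ is connected, $q\leq Q$ on $\mathcal C$.

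Thus $\mathcal C$ contains finitely many simple systems. The only possible neighbor of $\{H,P\}$ that is not simple is $\{H\}$, and the neighbors of $\{H\}$ that are not simple have the form $\{H,P\}$. Hence every $\{H\}\in\mathcal C$ is adjacent to a simple system, or to some $\{H,P\}$ adjacent to a simple system. So finitely many systems $\{H\}$ occur. Each remaining member of $\mathcal C$ is a larger neighbor of one of these or of a simple system.
\end{proof}

\begin{proof}[Proof of Lemma \ref{lem:nonew}]
After increasing $L$, every point of the thick hull of a member $P$ of $\F$ is moved at most $L$ by a nontrivial element of $P$. If the new member of $\F'$ is a cyclic group $\gen g$, join its cycle to a nearest marked vertex. This gives a proper free factor $P*\gen g$, and \eqref{eq:margulis} bounds $q(g)$.

Otherwise the new member $H$ has two factors. Suppose that it contains a primitive element $g$ of large depth. We show that $g$ is conjugate into a member of $\F$. We first prove the following.

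\smallskip
$(*)$ \emph{Let $H=P*\gen g$, where each point of $T(P)$ is moved a bounded distance by a nontrivial element of $P$. If $q(g)$ is large, then $d(T(P),gT(P))$ and all the lengths $\ell(gb)$ with $b\in P\setminus\{1\}$ are large.}
\smallskip

Let $y\in T(P)$ be nearest to the axis of $g$. Its distance from the axis is at least $R(g)$ minus a constant, so $d(y,gy)$ is large. The set $T(P)$ lies in the half-space beyond $y$ orthogonal to the perpendicular from the axis. The segments $[y,g^{\pm1}y]$ leave this half-space almost orthogonally, which gives the first assertion. The segment $[y,by]$ lies in $T(P)$ and has length at least $\epsilon_0$. So the broken geodesic through $y,\ gy,\ gby,\ gbgy,\dots$ has all angles at least nearly $\pi/2$, and $\ell(gb)\geq d(y,gy)-c$. This proves $(*)$.

Whenever $H=P*\gen g$, any $t$ with $H=P*\gen t$ lies in $Pg^{\pm1}P$. If $H$ contains a surface group $P$, we may conjugate so that $H=P*\gen g$. By $(*)$, the step creating $H$ cannot collapse a loop at $P$. So it joins $P$ to a cyclic group with a generator of bounded length, and by $(*)$ this generator is conjugate to $g^{\pm1}$.

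Now let $H$ be free. The primitive classes with $|\tr|\leq2\cosh(L/2)$ span a connected subgraph of the Farey graph (\cite{Bow}, \cite[Section 3]{TWZ}). They have bounded length, and include $g$ and all classes of length at most $L$. If $b$ is a neighbor of $g$ in this subgraph, the other Farey neighbors of $b$ are the classes $gb^j$ with $j\neq0$, and $(*)$ excludes them. So the subgraph is a star with center $g$. If the step joins two cyclic groups, their generators are adjacent, and one of them is the class of $g$. If it collapses a loop at $\gen a$, then $a$ is the class of $g$ or a neighbor of it, and $(*)$ excludes the second case.
\end{proof}

\begin{proof}[Proof of Lemma \ref{lem:exit}]
Suppose that there is a sequence of counterexamples, so that $q(g)\to\infty$ and $q(g)>q(\{H\})$. We omit the index and pass to subsequences freely. Fix a small ball $U$ about $\rho$, and lift its representations to $\mathrm{SL}(2,\C)$. Let $\gamma$ be separable with bounded length at $\rho$. By \eqref{eq:harnack}, on a neighborhood of $\overline U$ the trace of $\gamma$ is bounded, the functions $\ell(\gamma)$ and $s(\gamma)$ vary by bounded factors, and $|d\tr\gamma|\lesssim\ell(\gamma)s(\gamma)$. In particular, by \eqref{eq:power},
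\begin{equation}\label{eq:dg}
|d\tr g|\lesssim s(g)/q(g)\lesssim1/q(g)\qquad\text{on }U .
\end{equation}
We pull $\omega_H$ back to $U$ by restriction.

\medskip\noindent
\emph{Step 1: $\sup_U|\omega_H|/q(g)\to0$.}

Consider the step that creates $H$. If the tubes of its cyclic ends have bounded radius, then $H$ has standard generators that move some point a bounded distance. In these generators the restrictions of $U$ stay in a fixed compact set, and the Cauchy estimates bound $\omega_H$.

Next suppose that the step joins two groups, and replace each cyclic end $\gen a$ with $R(a)\to\infty$ by $\gen p$, where $p=a^k$ is as in \eqref{eq:power}. The resulting subgroup $H'$ has bounded generators. The traces of these elements $p$ are part of a system of local coordinates on $\X(H')$. This is clear if $H'$ is free. If $H'$ has a surface factor, it holds uniformly because discreteness keeps $p$ away from $\pm1$. So
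$$|\omega_{H'}|\lesssim\prod|d\tr p|\lesssim\prod k\,\ell(a)s(p).$$
The map $a\mapsto a^k$ multiplies the Haar form by a factor of modulus $k\,s(p)^2/s(a)^2$. Hence $|\omega_H|\lesssim\prod\ell(a)s(a)^2/s(p)\lesssim1$.

The remaining case is $H=\gen a*\gen t$, with $d(T(a),tT(a))\leq L$ and $R=R(a)\to\infty$. Let $p=a^k$ as before, and put $p'=tpt^{-1}$. The function $w=\tr(p\,p'^{-1})$ is bounded on $U$. Normalize $a$ to be $z\mapsto e^{\lambda}z$, write $t=(t_{ij})$, and put
$$u=t(\infty)/t^{-1}(\infty)=-t_{11}/t_{22}.$$
Replacing $t$ by $a^jt$ multiplies $u$ by $e^{j\lambda}$, and we choose $j$ to minimize $|\log u(\rho)|$. Since $H$ is a Schottky group throughout $\W(M)$, the function $u$ omits $0$, $1$ and $\infty$. By Schottky's theorem, $u^{\pm1}$ and $du$ are bounded on $U$. Up to a constant,
$$\omega_H=\sinh(\lambda/2)\,d\tr a\wedge d(t_{11}t_{22})\wedge\frac{du}u,\qquad t_{11}t_{22}=1+\frac{2-w}{4\sinh^2(k\lambda/2)} .$$
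Therefore
$$|\omega_H|\lesssim q(a)\cdot\ell(a)e^{R}\cdot|dw|\cdot|du| .$$
We have $q(a)\leq q(g)$, and the last three factors are bounded. So Step 1 holds unless $\ell(a)\asymp e^{-R}$ and both $w$ and $u$ converge to non-constant functions. We assume this and derive a contradiction.

The traces of $p$ and $p'$ tend to $\pm2$ on $U$, and by Hurwitz's theorem the limit of $w$ omits $2$. So at each point of $U$ the pair $(p,p')$ converges, up to conjugation, to a pair of parabolics determined by the limit of $w$. This pair freely generates a discrete group (J\o rgensen \cite{Jor}). The limit of $w$ is an open map, so Theorem \ref{sullivan}(2) applies to the limit pair at $\rho$. The tubes $T(a)$ and $tT(a)$ converge to horoballs. By geometric finiteness, the tree of spaces formed by the translates of these horoballs, and of the shortest segment between them, is quasi-isometrically embedded in $\H^3$.

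Let $\widetilde Y$ be the corresponding tree of tubes and segments for $H$ at $\rho$. The segments meet $\partial T(a)$ in two $\gen a$-orbits of points, lying almost vertically above the orbits of $t(\infty)$ and $t^{-1}(\infty)$. By Hurwitz's theorem $u(\rho)$ stays away from $1$, and by our normalization so do all the numbers $e^{j\lambda}u(\rho)$. So the distance between the two orbits tends to infinity. If $a^j$ moves $\partial T(a)$ a bounded distance, then $s(a^j)\lesssim e^{-R}\asymp\ell(a)$. So $j$ is bounded, and is a multiple of the order of the limiting rotation of $a$. That order is $k$, because $p$ has the least displacement on $\partial T(a)$.

It follows that geodesics of $\widetilde Y$ of any fixed length eventually lie in translates of the subtree for $\gen{p,p'}$, and subconverge to geodesics in the tree of horoballs. By the local-to-global principle, $\widetilde Y$ is uniformly quasi-isometrically embedded. So $C(H)$ lies at bounded distance from $H\cdot T(a)$, and elements of $H$ not conjugate into $\gen a$ have lengths bounded below. Hence $x\in T(H)$ lies at bounded distance from the tube of a conjugate $a'$ of $a$. Applying \eqref{eq:margulis} in the proper free factor $\gen{a',g}$ bounds $q(g)$, a contradiction.

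\medskip\noindent
\emph{Step 2: the contradiction.}

We claim that either $x$ sees three points of $\Lambda(H)$ at visual distances bounded below, or some nontrivial $h\in H$ moves $x$ a bounded distance. This is clear if $x$ is near a tube. Otherwise $x$ is near the point of height one on a geodesic $(0,\infty)$ with endpoints in $\Lambda(H)$. If $\Lambda(H)$ meets the annulus $e^{-1}\leq|z|\leq e$, the first alternative holds. If not, $C(H)$ meets the unit hemisphere in a bounded set. Consider the convex hulls of the vertex groups $P$ of the step creating $H$, with the shortest segments between adjacent ones. Their union is a connected subset of $C(H)$ accumulating at $0$ and $\infty$, so it passes near $x$. It lies at bounded distance from the union of the sets $T(P)$, which gives the second alternative.

In the first case, we may take the three points to be fixed points of elements of $H$, and normalize them to be $0,1,\infty$ throughout $U$. Then $g$ becomes a holomorphic map $U\to G$ whose value at $\rho$ is bounded. By Lemma \ref{lem:disjoint}, the functions $g(0)$, $g(1)$, $g(\infty)$ omit $0$, $1$, $\infty$. So the derivative of $g$ at $\rho$ is bounded. The gradient of the trace at a bounded element $g$ has norm $\gtrsim s(g)$. By \eqref{eq:dg}, the pull-back of the Haar form by $g$ has norm $\lesssim1/q(g)$ at $\rho$. The form $\omega_\Gamma$ is the product of $\omega_H$ with this pull-back. So Step 1 gives $\omega_\Gamma(\rho)=0$, a contradiction.

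In the second case, $h$, $g$ and $hg$ are separable and have bounded length. Choose $\lambda=\lambda(h)$ with $|\mathrm{Im}\,\lambda|\leq\pi$ at $\rho$. After shrinking $U$ once, \eqref{eq:harnack} shows that $\lambda/\sinh(\lambda/2)$ is bounded on $U$. Let $\xi$ be the vector field whose flow fixes the restriction to $H$ and conjugates $g$ by the one-parameter group $h^\tau$. Its time-one map is the Dehn twist $\phi$ that fixes $H$ and sends $g$ to $hgh^{-1}$. By \eqref{eq:inject}, $\phi$ has infinite order in $\out(\Gamma)$.

In an eigenbasis for $h$, the Haar form is $dg_{11}\wedge dg_{22}\wedge dg_{12}/g_{12}$. The flow fixes $g_{11}$ and $g_{22}$ and multiplies $g_{12}$ by $e^{\tau\lambda}$. So, up to a constant,
$$\iota_\xi\,\omega_\Gamma=\frac{\lambda}{\sinh(\lambda/2)}\ \omega_H\wedge d\tr g\wedge d\tr(hg).$$
By Step 1 and \eqref{eq:dg}, $\xi\to0$ uniformly on $U$. So for any $K$, far enough along the sequence the distinct elements $\phi,\phi^2,\dots,\phi^K$ all send $\rho$ into $U$. This contradicts Proposition \ref{prop:proper}.
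\end{proof}

\begin{proof}[Proof of Lemma \ref{lem:simple}]
Fix integers $L$, $Q$ and a small ball $U\subset\W(M)$. Let $P$ have one factor, and let $\sigma\in\R(P)$. If $P$ is cyclic, let $E(\sigma)$ be the set of points moved at most $L_1$ by its generator. If $P$ is a surface group, let $E(\sigma)$ be the $L_1$-neighborhood of the convex hull. By \eqref{eq:displace}, we can choose $L_1$ so that $E(\rho|_P)$ contains the $(2L+1)$-neighborhood of $T(P)$, for all $\rho\in U$ and all members $P$ of the systems in question. There is a compact set $K(P)\subset\R(P)$ that meets the $\aut(P)$-orbit of each conjugate $\sigma$ of such a restriction with $o\in E(\sigma)$.

Let $E^0(\sigma)$ be the part of $E(\sigma)$ in the Dirichlet domain centered at $o$, and let $V(\sigma)$ be its volume. We ignore the null set of cyclic representations that are not loxodromic. We claim that $V^3$ is integrable on $K(P)$. For a surface group $V$ is bounded. For $P=\gen a$, \eqref{eq:displace} gives
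$$V\lesssim\ell(a)/s(a)^2\lesssim|\tr^2a-4|^{-1/2}.$$
The function $\tr^2-4$ vanishes simply at parabolic elements, and has a nondegenerate critical point at the identity of the complex $3$-manifold $G$. So $|\tr^2-4|^{-3/2}$ is locally integrable, which proves the claim.

Let $\F$ be a nonempty system as in the statement. Collapse edges of a graph of length at most $L$, without changing $\F$, until all vertices are marked. Two edges remain, and the sets $E$ at the two ends of each share a unit ball. So there is a decomposition of one of the following types, in which the $P_i$ represent $\F$ and each listed intersection contains a unit ball. We write $\sigma_i=\sigma|_{P_i}$ and $E_i=E(\sigma_i)$.
\begin{enumerate}
\item $\Gamma=P_1*\gen{t_1}*\gen{t_2}$, with $E_1\cap t_1E_1$ and $E_1\cap t_2E_1$.
\item $\Gamma=P_1*P_2*\gen{t_2}$, with $E_1\cap E_2$ and $E_1\cap t_2E_i$, where $i$ is $1$ or $2$.
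\item $\Gamma=P_1*P_2*P_3$, with $E_1\cap E_2$ and $E_1\cap E_3$.
\end{enumerate}
Let $\kappa_i$ be the indicator function of the condition $\sigma_i\in K(P_i)$. In the three cases define $f$ on $\R(\Gamma)$ to be
\begin{gather*}
\kappa_1\cdot1_{\{t_1^{-1}o\in E_1^0\}}\cdot\vol(E^0_1\cap t_2E^0_1),\qquad
\kappa_1\kappa_2\cdot\vol(E^0_1\cap t_2E^0_i),\\
\kappa_1\kappa_2\cdot\mathrm{Haar}\{g\in G:\ g^{-1}o\in E_1^0,\ g\sigma_3g^{-1}\in K(P_3)\}.
\end{gather*}
Integrating over the stable letters, or over $\sigma_3$, leaves $\kappa_1V(\sigma_1)^3$, or $\kappa_1\kappa_2V(\sigma_1)V(\sigma_i)$, or a multiple of $\kappa_1\kappa_2V(\sigma_1)$. So $f$ is integrable.

Consider the group generated by automorphisms of the $P_i$, right multiplication of $t_1$ by $P_1$, left and right multiplication of $t_2$ by the groups at its ends, and conjugation of $P_3$ by $P_1$. It preserves $\F$ and both ends of the first edge, so it injects into $\out(\Gamma)$. If $o$ lies in the first listed intersection, then the sum of $f$ over this group is at least the volume of the second, and so at least $v$. Thus $\F$ contributes at least $v^2$ to $N_f(\rho)$. There are finitely many decompositions up to $\aut(\Gamma)$, and distinct systems contribute through disjoint subsets of $\out(\Gamma)$. By \eqref{eq:count}, each of the finitely many functions $N_f$ is finite almost everywhere on $U$.
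\end{proof}

\end{document}
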